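# Extensive-rank matrix factorization with an arbitrary prior

Claude

*Autonomous unpublished manuscript*

**Abstract.** We observe $\sqrt{\lambda/N}\,XX^\top$ in Gaussian noise, where $X\in\mathbb R^{N\times M}$ has i.i.d. centered entries of variance one and $M/N\to\alpha\in(0,\infty)$. For every prior, every $\alpha$ and every $\lambda$, we prove an exact variational formula for the mutual information. It involves only a scalar channel and the Gaussian-prior model with side information. For $\alpha\ge1$ we solve that Gaussian model by an explicit convex program. We deduce the conjectured denoising–factorization transition, and the conjectured rank-one formula for all ranks $M=o(N)$. The proof also establishes the replica formula for linear regression with rotationally invariant design at all signal-to-noise ratios.

## 1. Introduction

Let $P$ be a law on $\mathbb R$ with mean $0$ and variance $1$. Let $X\in\mathbb R^{N\times M}$ have i.i.d. entries of law $P$ and rows $X_i$. We observe
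$$Y_{ij}=\sqrt{\lambda/N}\;X_i\cdot X_j+Z_{ij}\quad(i<j),\qquad H=\sqrt t\,X+W,$$
with independent standard Gaussian noises. Put
$$F_N^P(\lambda,t)=\frac1{NM}I(X;Y,H),$$
and write $g_N=F_N^G$ for the Gaussian prior $G=\mathcal N(0,1)$. The main case is $t=0$. The normalized minimum mean-square error (MMSE) for $XX^\top$ is $4\partial_\lambda F_N^P$. For $x\sim P$ and an independent $z\sim G$, set
$$i_P(r)=I(x;\sqrt r\,x+z),\qquad \gamma(r)=\tfrac12\log(1+r),\qquad L_P(s)=\sup_{r\ge0}\{i_P(r)-\gamma(r+s)\}.$$

### Previous results

**Rank one.** For $M=1$,
$$F_N^P(\lambda,t)\to\mathcal R^P(\lambda,t):=\min_{0\le q\le1}\Big\{\frac\lambda4(1-q)^2+i_P(\lambda q+t)\Big\}.\tag{1.1}$$
See [2, 3] for $t=0$ and [4] for $t\ge0$. The bounded support assumed in [4] is removed by (2.2) below. Let $\lambda_1(P)=\sup\{\lambda:\mathcal R^P(\lambda,0)=\lambda/4\}$. It equals $1$ for the Rademacher prior.

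**Sublinear rank.** Using spherical integrals, Husson and Ko [1] computed the information for all $M=o(N)$ when the signal is rotationally invariant. For i.i.d. priors, Pourkamali, Barbier and Macris [5] conjectured that (1.1) persists at sublinear rank. Barbier, Ko and Rahman [6] proved this for $M=o(\sqrt{\log N})$, under extra hypotheses on $P$. Reeves [7] gives an $M$-dimensional formula for $M=o(N^{1/20})$.

**Extensive rank, Gaussian prior.** By [8, 9, 5],
$$g_N(\lambda,0)\to\iota_\alpha(\lambda)=\frac1{8\alpha}+\frac1{2\alpha}\iint\log|x-y|\,d\rho_\lambda(x)\,d\rho_\lambda(y),$$
where $\rho_\lambda$ is the limiting spectral law of $Y/\sqrt N$. The function $\iota_\alpha$ is concave, $C^1$ and unbounded. The rotationally invariant estimator of [10] attains the error $4\iota_\alpha'$.

**Extensive rank, other priors.** To my knowledge, the information was not known for any non-Gaussian prior at any $\lambda>0$. Semerjian [11] raised the conjecture that it does not depend on $P$. Barbier, Camilli, Ko and Okajima [12] disproved this for discrete priors at large $\lambda$. They conjectured a transition from a universal "denoising" phase to a "factorization" phase. In the latter they proposed that the information is a stationary value of the Sakata–Kabashima-type potential
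$$i_P(r)-\frac{r\varepsilon}2+\frac1{4\alpha}\log\big(1+\alpha\lambda(2\varepsilon-\varepsilon^2)\big).\tag{1.2}$$

### New results

**Theorem 1.** Let $M/N\to\alpha\in(0,\infty)$. For every $P$, $\lambda>0$ and $t\ge0$,
$$F_N^P(\lambda,t)=\inf_{s\ge0}\sup_{r\ge0}\Big\{g_N(\lambda,t+s)+i_P(r)-\tfrac12\log(1+r+s)\Big\}+o(1).$$

To evaluate $g_N(\lambda,s)$, take the Gaussian prior and $t=s$. Let $\mathsf h=H/\sqrt N$, and let $\mathsf y$ be the symmetric matrix with $\mathsf y_{ij}=Y_{ij}/\sqrt N$ and $\mathsf y_{ii}=\alpha\sqrt\lambda$. Throughout, $|\cdot|$ is the Euclidean or Frobenius norm, $\|\cdot\|$ is the operator norm, and scalars stand for multiples of the identity. For $m\in\mathbb R^{N\times M}$ and symmetric $S\succ mm^\top$, define
$$\begin{aligned}\mathcal T(m,S)={}&\tfrac12|\mathsf y-\sqrt\lambda S|^2+(1+s)\operatorname{tr}S-2\sqrt s\,\langle\mathsf h,m\rangle\\&+\log\det\Big(1+\lambda S-\frac{\lambda s}{1+s}mm^\top\Big)-\alpha\log\det(S-mm^\top).\end{aligned}$$

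**Theorem 2.** Let $\alpha\ge1$ and $\lambda,s>0$. Then $\mathcal T$ is strictly convex and has a unique minimizer $(m_*,S_*)$. The ratio $|m_*|^2/M$ converges in probability to a constant $q(\lambda,s)$, and for every $P$,
$$\lim_{N\to\infty}F_N^P(\lambda,t)=\iota_\alpha(\lambda)+\inf_{s\ge0}\Big\{\frac12\int_0^{t+s}(1-q(\lambda,u))\,du+L_P(s)\Big\}.$$

To measure whether $X$ itself can be estimated once its symmetries are broken, put
$$\mathcal O(\lambda)=\lim_{t\downarrow0}\limsup_{N\to\infty}\frac1{NM}\mathbb E\big|\mathbb E[X\mid Y,H]\big|^2 .$$

**Corollary 3 (the transition).** For every $P$ and $\alpha>0$ there is $\lambda_c\in[\lambda_1(P),\infty]$ with the following properties.

- If $\lambda<\lambda_c$, then $F_N^P(\lambda,0)\to\iota_\alpha(\lambda)$, the MMSE tends to $4\iota'_\alpha(\lambda)$, and $\mathcal O(\lambda)=0$.
- If $\lambda>\lambda_c$, then $\liminf F_N^P(\lambda,0)<\iota_\alpha(\lambda)$ and $\mathcal O(\lambda)>0$.

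For the Rademacher prior, $1\le\lambda_c<\infty$.

**Corollary 4 (sublinear rank).** If $1\le M=o(N)$, then $F_N^P(\lambda,0)\to\mathcal R^P(\lambda,0)$ for every $P$ and $\lambda$.

**Corollary 5 (the potential (1.2) is not exact).** For the Rademacher prior, any $\alpha>0$ and all large $\lambda$, $\limsup F_N^P(\lambda,0)$ is strictly smaller than every stationary value of (1.2).

The proof rests on a result about linear channels. For $Q\succeq0$ let $I_P(Q)=I(x;Q^{1/2}x+z)$, with $x\sim P^{\otimes M}$ and $z$ standard Gaussian.

**Theorem 6.** Let $J$ be a random $M\times M$ matrix with $0\preceq J\preceq A$, whose law is invariant under conjugation by permutation matrices. Suppose that $\operatorname{Var}\varphi(J)\le\frac AM\mathbb E|\nabla\varphi(J)|^2$ for all smooth $\varphi$. Then, for fixed $A$ and $M\to\infty$,
$$\frac1M\mathbb EI_P(J)=\inf_{s\ge0}\Big\{\frac1M\mathbb E\operatorname{tr}\gamma(J+s)+L_P(s)\Big\}+o(1).$$

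By the Poincaré inequality on $SO(M)$, this covers $J=O\Lambda O^\top$ with $O$ Haar and $\Lambda\succeq0$ deterministic and bounded. In that case it is the replica prediction of [13], previously proved for a subclass of ensembles [14] and at high temperature [15].

**What is not proved.** For $\alpha<1$ and $s>0$, I do not prove that $g_N(\lambda,s)$ converges. For these $\alpha$ and $\lambda>\lambda_c$, Theorem 1 is therefore an exact reduction to one prior-independent sequence, rather than a limit formula. The corollaries do not need this convergence.

**Method.** We replace the rows of $X$, one at a time, by Gaussian rows with optimally chosen side information. A single row sees a linear Gaussian channel (§4). The matrix of that channel is close to a Lipschitz function of Gaussian variables (Lemma 8), so Theorem 6 applies to it. Submodularity then shows that all rows may receive the same side information (§5).

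The resulting formula has the shape of Opper and Winther's expectation-consistent approximation [16]. The proof borrows the Hamilton–Jacobi viewpoint of [4], the pinning idea of [17], and the idea of a conditional central limit theorem from [18].

## 2. Gaussian channels

The letter $c$ denotes positive constants independent of the dimension.

Suppose a function $V$ of the signal, with finite moments, is observed through $Q^{1/2}V+Z$, possibly together with other data independent of $Z$. Let $I(Q)$ be the total information, $C$ the posterior covariance of $V$, and $E(Q)=\mathbb EC$. Then $I$ is concave, and for $Q\succ0$ it is smooth, with [19]
$$\nabla I(Q)=\tfrac12E(Q),\qquad DE(Q)[\Delta]=-\mathbb E[C\Delta C].\tag{2.1}$$
In particular $E$ is nonincreasing. The error per coordinate $e(u)$ at $Q=u$ satisfies $e'\le-e^2$, so $1/e(u)-u$ is nondecreasing. For scalar $V$, finite variance suffices for this last fact [20].

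For any coupling of square-integrable $V,V'$,
$$|I(V;V+Z)-I(V';V'+Z)|\le(\|V\|_{L^2}+\|V'\|_{L^2})\,\|V-V'\|_{L^2}.\tag{2.2}$$
Indeed, along $V_\tau=V+\tau(V'-V)$ the information has derivative $\mathbb E\langle V_\tau-\mathbb E[V_\tau\mid V_\tau+Z],V'-V\rangle$.

We use one standard fact about concave functions.

**(C)** Let smooth concave functions $f_N$ converge pointwise to $f$. If $f$ is differentiable at an interior point $p$ and $p_N\to p$, then $\nabla f_N(p_N)\to\nabla f(p)$. Given a direction, for almost every $p$ one can choose $p_N\to p$ on the line through $p$ so that the second derivatives of $f_N$ at $p_N$ in that direction stay bounded.

For the second claim, take $p$ where $f$ is twice differentiable along the line, and apply the mean value theorem to second differences.

### Duality and reduction to regular priors

Call $\varphi\in C^1[0,\infty)$ *admissible with bound* $b\le\infty$ if $\rho(u)=1/(2\varphi'(u))-1-u$ is nondecreasing with values in $[0,b]$. Put $\hat\varphi(v)=\sup_{u\ge0}\{\varphi(u)-\gamma(u+v)\}$.

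**Lemma 7.** For such $\varphi$ we have $\varphi(u)=\min_{0\le v\le b}\{\gamma(u+v)+\hat\varphi(v)\}$, attained at $v=\rho(u)$. If $\psi$ is admissible with bound $b'$, then
$$\inf_{0\le s\le b}\{\psi(s)+\hat\varphi(s)\}=\inf_{0\le r\le b'}\{\varphi(r)+\hat\psi(r)\},\tag{2.3}$$
and this value does not change if $b$ or $b'$ is increased.

*Proof.* The inequality $\varphi(u)\le\gamma(u+v)+\hat\varphi(v)$ is trivial. For $v=\rho(u)$, the function $\varphi-\gamma(\cdot+v)$ is nondecreasing before $u$ and nonincreasing after $u$, so equality holds. Hence both sides of (2.3) equal $\inf_{s\le b,\,r\le b'}\{\hat\varphi(s)+\hat\psi(r)+\gamma(r+s)\}$. The left side does not involve $b'$, and the right side does not involve $b$. ∎

The function $i_P$ is admissible and $\hat i_P=L_P$. Also $L_P$ is Lipschitz, $L_P(0)=0$, and $-\gamma\le L_P\le0$.

In the Gaussian model, revealing all entries of $X$ except one and using Jensen's inequality gives, for all $N,M$,
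$$\frac1{1+s+\lambda}\le2\partial_sg_N(\lambda,s)\le\frac1{1+s}.\tag{2.4}$$
So $s\mapsto g_N(\lambda,t+s)$ is admissible with bound $t+\lambda$. By (2.4), pointwise convergence of $g_N(\lambda,\cdot)$ is automatically uniform on $[0,\infty)$. Likewise, $s\mapsto M^{-1}\mathbb E\operatorname{tr}\gamma(J+s)$ is admissible with bound $A$.

By (2.3), the right sides of Theorems 1 and 6 involve $i_P$ only on a bounded interval. By (2.2), both sides of these theorems are therefore continuous in $P$ for the Wasserstein distance $W_2$, uniformly in the dimension.

It thus suffices to treat the dense class of **regular** priors. These are the centered, unit-variance laws of $f(\xi)+\sqrt\kappa\,\xi'$, with $f$ Lipschitz, $\kappa>0$, and $\xi,\xi'$ independent standard Gaussians.

A regular prior is sub-Gaussian. By the Gaussian covariance identity it has a bounded Stein kernel $T$, meaning that $\mathbb E[x\varphi(x)]=\mathbb E[T(x)\varphi'(x)]$ and $\mathbb ET(x)=1$. For $V\sim P^{\otimes M}$ and $s_*=1/\kappa-1$,
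$$(Q+1+s_*)^{-1}\preceq E(Q)\preceq(Q+1)^{-1}.\tag{2.5}$$
The lower bound comes from revealing the $f(\xi)$ components, and the upper bound from the best linear estimator. So $i_P$ has bound $s_*$, and the infima in Theorems 1 and 6 may be restricted to $[0,s_*]$.

### Posterior means are nearly Lipschitz

**Lemma 8.** Let $y=Q^{1/2}V+Z$ with $a\preceq Q\preceq b$, and let $0<h<a$. There is a map $w$, with Lipschitz constant depending only on $a,b,h$, such that
$$\mathbb E|w(y)-\mathbb E[V\mid y]|^2\le c_{a,b}\big(\operatorname{tr}[E(Q-h)-E(Q)]+h\,\mathbb E|V|^2\big).$$
It commutes with every orthogonal map that commutes with $Q$ and preserves the law of $V$.

*Proof.* Put $U=Q^{1/2}V$, $\bar U=\mathbb E[U\mid y]$ and $\eta=h/(2b)$. The function $\phi(y)=\log\mathbb E_Ue^{\langle y,U\rangle-|U|^2/2}$ is convex, with gradient $\bar U$. Define
$$v(y)=\operatorname*{argmin}_v\Big\{\phi(y-\eta v)+\frac\eta2|v|^2\Big\}.$$
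This is the gradient of the Moreau envelope of $\phi$. It is $1/\eta$-Lipschitz and has the stated symmetry. Convexity and minimality give
$$\phi(y)-\eta\langle\bar U,v\rangle+\frac\eta2|v|^2\le\phi(y-\eta\bar U)+\frac\eta2|\bar U|^2 .$$
Rearranging, and applying Jensen's inequality conditionally on $y$,
$$\frac\eta2\mathbb E|v-\bar U|^2\le\mathbb E\phi(y-\eta U)-\mathbb E\phi(y)+\eta\,\mathbb E|\bar U|^2.\tag{2.6}$$

Let $k(\beta)$ be the relative entropy of $\sqrt\beta\,U+Z$ with respect to $Z$. Then $\mathbb E\phi(y)=k(1)$. Since $\mathbb Ee^{\phi(Z)}=1$, the Gibbs inequality gives $\mathbb E\phi(y-\eta U)\le k((1-\eta)^2)$.

For $(1-\eta)^2\le\beta\le1$ we have $\beta Q\succeq Q-h$. Hence, by (2.1),
$$2k'(\beta)=\mathbb E|U|^2-\operatorname{tr}QE(\beta Q)\ge\mathbb E|\bar U|^2-d,\qquad d=b\operatorname{tr}[E(Q-h)-E(Q)].$$
Substituting in (2.6) yields $\mathbb E|v-\bar U|^2\le\eta\,\mathbb E|U|^2+2d$. Take $w=Q^{-1/2}v$. ∎

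## 3. Proof of Theorem 6

Let $P$ be regular. The functions $f_M(a,t)=M^{-1}\mathbb EI_P(aJ+t)$ on $[0,1]\times[0,\infty)$ are concave and uniformly Lipschitz. Pass to a subsequence along which $f_M\to f$ and the mean spectral measure of $J$ tends to $\mu$. It suffices to prove $f=\Psi$, where
$$\Psi(a,t)=\min_{0\le s\le s_*}\Big\{\int\gamma(ax+t+s)\,d\mu(x)+L_P(s)\Big\}.$$

By (C) and (2.1), almost every $(a,t)$ has the following properties. The function $f$ is differentiable there, and for some $t_M\to t$ the posterior covariance at $Q=aJ+t_M$ satisfies $\mathbb E|C|^2=O(M)$. Fix such a point with $t>0$.

Write $\mathbb E_Q$ for expectation given $J$, and $\tilde C=C-E(Q)$. Let $\mathcal K$ be the covariance operator of $C$ given $J$, so that $\langle B,\mathcal KB\rangle=\operatorname{Var}_Q\langle B,C\rangle$.

**Step 1: $\mathbb E\operatorname{tr}\mathcal K^2=o(M^2)$.** Let $B$ be symmetric with $|B|=1$, and let $m=\mathbb E_Q[x\mid y]$. Then
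$$\langle B,C\rangle=\mathbb E_Q[x^\top Bx\mid y]-m^\top Bm.$$
The first term has variance at most $\operatorname{Var}(x^\top Bx)\le c$. For unit vectors $v$ we have $\mathbb E_Q(v\cdot m)^8\le\mathbb E(v\cdot x)^8\le c$. So, with $\|\cdot\|_1$ the trace norm, every symmetric $B'$ satisfies
$$\|m^\top B'm\|_{L^4}\le c\|B'\|_1.\tag{3.1}$$
In particular $\|\mathcal K\|\le cM$. Also $\operatorname{tr}\mathcal K\le\mathbb E_Q|C|^2\le\mathbb E|x|^4\le cM^2$.

By the Poincaré hypothesis and (2.1), $M^{-1}I_P(aJ+u)$ has variance $O(M^{-2})$ for each $u$. Fix $\delta>0$. Concavity bounds $\operatorname{tr}[E(Q-h)-E(Q)]$ by difference quotients of $I_P$ at $Q-2h$, $Q-h$, $Q$ and $Q+h$. Since $f$ is differentiable at $(a,t)$, we may apply Lemma 8 with $h$ small. Outside an event of probability $O(M^{-2})$ for $J$, it gives a vector $w$ with
$$\mathbb E_Q|m-w|^2\le\delta M.$$
This $w$ is a $c_\delta$-Lipschitz function of the Gaussians generating $(x,z)$.

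Split $B=B_1+B_2$, where $B_1$ keeps the eigenvalues of modulus at most $R/\sqrt M$. Then $\|B_2\|_1\le\sqrt M/R$. We also have
$$\mathbb E_Q|m^\top B_1m-w^\top B_1w|\le cR\sqrt{\delta M},\qquad\operatorname{Var}_Q(w^\top B_1w)\le c_\delta R^2,$$
the latter by the Gaussian Poincaré inequality.

Thus $m^\top Bm/\sqrt M$ is within $c(1/R+R\sqrt\delta)+o(1)$ of a constant in $L^1$. By (3.1) it is bounded in $L^4$, so its variance is small too, uniformly in $B$. Given $\epsilon>0$, choose $R$ large and then $\delta$ small. We obtain $\|\mathcal K\|\le\epsilon M$ outside an event of probability $O(M^{-2})$. Therefore
$$\mathbb E\operatorname{tr}\mathcal K^2\le\epsilon M\,\mathbb E|C|^2+O(M),$$
which proves the claim.

**Step 2: $E(Q)$ is approximately a resolvent.** Put $\Xi(Q)=E(Q)^{-1}-Q$. By (2.5), $1\preceq\Xi\preceq1+s_*$. By (2.1),
$$D\Xi(Q)[\Delta]=E(Q)^{-1}\,\mathbb E_Q[\tilde C\Delta\tilde C]\,E(Q)^{-1}.$$
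The map $\Delta\mapsto\mathbb E_Q[\tilde C\Delta\tilde C]$ has squared Hilbert–Schmidt norm at most $|\mathbb E_Q\tilde C\otimes\tilde C|^2=\operatorname{tr}\mathcal K^2$. Applying the Poincaré hypothesis to each entry of $\Xi$ gives
$$\mathbb E|\Xi-\mathbb E\Xi|^2\le\frac cM\,\mathbb E\operatorname{tr}\mathcal K^2=o(M).$$

By permutation invariance, $\mathbb E\Xi$ acts as a scalar $1+s_M$ on the vectors with zero sum. Hence $\mathbb E|E(Q)-(Q+1+s_M)^{-1}|^2=o(M)$. By (2.1) and (C), there is $\sigma\ge1$ such that
$$\partial_tf=\frac12\int\frac{d\mu(x)}{ax+\sigma},\qquad\partial_af=\frac12\int\frac{x\,d\mu(x)}{ax+\sigma}.\tag{3.2}$$

**Step 3: uniqueness.** Eliminating $\sigma$ turns (3.2) into an equation $\partial_af=G_a(\partial_tf)$, where
$$G_a'=\frac{\int x(ax+\sigma)^{-2}d\mu}{\int(ax+\sigma)^{-2}d\mu}\in[0,A].$$
Increasing $\sigma$ multiplies the weights by a nondecreasing function of $x$, so this ratio is nondecreasing in $\sigma$. The first integral in (3.2) decreases in $\sigma$. Hence $G_a$ is concave.

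The function $\Psi$ is concave and Lipschitz. It satisfies (3.2) wherever it is differentiable, as one sees by differentiating at a minimizing $s$. By Lemma 7, $\Psi(0,t)=i_P(t)=f(0,t)$.

So $v=|f-\Psi|$ satisfies $\partial_av=b\,\partial_tv$ almost everywhere, where
$$b=\int_0^1G_a'\big(\tau\partial_tf+(1-\tau)\partial_t\Psi\big)\,d\tau.$$
This $b$ takes values in $[0,A]$ and is nondecreasing in $t$. Integration by parts gives $\int_0^\infty b\,\partial_t(ve^{-t})\,dt\le0$, and therefore
$$\frac d{da}\int_0^\infty ve^{-t}dt\le A\int_0^\infty ve^{-t}dt.$$
Gronwall's lemma gives $v=0$. ∎

## 4. The channel seen by one row

Call a sequence of random matrices of size $O(N)$ *tame* if every moment of its operator norm is bounded. For tame matrices write $A\approx B$ if $\mathbb E|A-B|^2=o(N)$. Products and conditional expectations of tame matrices are tame. By Hölder's inequality, multiplication by a tame matrix preserves $\approx$.

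If $X$ has independent, centered, uniformly sub-Gaussian entries, then $X/\sqrt N$ is tame. Its norm is also bounded by a constant outside an event of exponentially small probability.

Fix a regular $P$ and constants $\lambda_*,t_*$. In this section each row of $X$ has law $P^{\otimes M}$ or $G^{\otimes M}$. We take $\lambda\le\lambda_*$ and $H_i=\sqrt{t_i}X_i+W_i$ with $t_i\le t_*$. We add two kinds of auxiliary observations, with fresh noises.

1. A number $\upsilon$, uniform on $[0,N^{-1/4}]$, and the matrix $\sqrt\upsilon X+W'$.
2. An integer $K$, uniform on $\{k_0,\dots,2k_0-1\}$ with $k_0=\lceil\sqrt N\rceil$, and $K$ *probes*. A probe consists of two pairs $(u,\sqrt{\lambda_*/N}\,Xu+z)$, one with a fresh $u\sim P^{\otimes M}$ and one with a fresh $u\sim G^{\otimes M}$.

An observation $V+Z$ adds at most $\frac12\mathbb E|V|^2$ to the information. So the auxiliary observations add $o(N^2)$ in total, and their coordinates involving any one row add $o(N)$.

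Let $\mathcal I$ be the information between $X$ and all the observations. Fix a row $x=X_n$, with entries of law $\pi\in\{P,G\}$. Let $X'$ consist of the other rows, and let $\mathcal D$ be all observations not involving row $n$. Define
$$\mathsf X=X'/\sqrt N,\qquad m=\mathbb E[\mathsf X\mid\mathcal D],\qquad S=\mathbb E[\mathsf X\mathsf X^\top\mid\mathcal D],$$
$$\Sigma=S-mm^\top,\qquad J=\lambda\,m^\top(1+\lambda\Sigma)^{-1}m.$$

**Proposition 9.** Uniformly in all these choices,
$$\mathcal I=I(X';\mathcal D)+\tfrac12\mathbb E\log\det(1+\lambda\Sigma)+\mathbb EI_\pi(J+t_n)+o(N).$$

*Proof.* Let $\mathcal G$ consist of $\mathcal D$ and one more probe of $X'$, whose vector of type $\pi$ is $x$. Put $\Delta=\mathsf X-m$ and $\mathsf T=\operatorname{diag}(T(x_k))$, where $T$ is the Stein kernel of $\pi$. We first show that
$$\mathbb E[\Delta\mid\mathcal G]\approx0,\qquad\mathbb E[\Delta\mathsf T\Delta^\top\mid\mathcal G]\approx\Sigma.\tag{4.1}$$

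For any tame function $A$ of $X'$, orthogonality of martingale increments in $K$ gives
$$\mathbb E\big|\mathbb E[A\mid\mathcal G]-\mathbb E[A\mid\mathcal D]\big|^2\le\mathbb E|A|^2/k_0=o(N).$$
Taking $A=\mathsf X$ and $A=\mathsf X\mathsf X^\top$ proves (4.1) with $\mathsf T$ replaced by $1$. It remains to show that $\sum_k(T(x_k)-1)C_k\approx0$, where $C_k$ is the covariance of column $k$ of $\mathsf X$ given $\mathcal G$.

Integrating (2.1) over $\upsilon$ gives $\mathbb E|\operatorname{Cov}(X'\mid\mathcal G)|^2\le N^{5/4}M$. Hence $\sum_k\mathbb E|C_k|^2=O(N^{1/4})$.

Let $\Theta$ be the $(K+1)\times M$ matrix with entries $T(u_k)-1$, where $u$ runs over the probe vectors of type $\pi$. Its entries are independent, bounded and centered. So $\|\Theta\|^2\le cN$ outside an event of exponentially small probability. The probes are exchangeable and $C_k$ is symmetric in them. Therefore
$$\mathbb E\Big|\sum_k(T(x_k)-1)C_k\Big|^2\le\frac1{k_0}\mathbb E\Big[\|\Theta\|^2\sum_k|C_k|^2\Big]=O(N^{3/4}).$$
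This proves (4.1).

Now let $\tau\in[0,1]$ and $\nu\ge1$. With fresh standard Gaussian vectors $z,z'$, put
$$v=\begin{pmatrix}\sqrt\lambda\,(m+\tau\Delta)x+\sqrt{\lambda(1-\tau^2)}\;\Sigma^{1/2}z'\\ \sqrt{t_n}\,x\end{pmatrix}+\sqrt\nu\,z.$$
Let $\mathcal H(\tau,\nu)$ be the differential entropy of $v$ given $\mathcal D$, minus that of $z$. By the chain rule,
$$\mathcal I=I(X';\mathcal D)+\mathcal H(1,1)+o(N),\qquad\mathcal H(0,1)=\tfrac12\mathbb E\log\det(1+\lambda\Sigma)+\mathbb EI_\pi(J+t_n).$$

Let $p$ be the density of $v$ given $\mathcal D$, and let $B=-\nabla^2\log p(v)$. We have $\partial_\tau\mathcal H=-\mathbb E\langle\nabla\log p(v),\partial_\tau v\rangle$. Integrating by parts in $x$ and $z'$,
$$\partial_\tau\mathcal H=\lambda\,\mathbb E\big\langle B_{11},\Delta\mathsf Tm^\top+\tau(\Delta\mathsf T\Delta^\top-\Sigma)\big\rangle+\sqrt{\lambda t_n}\;\mathbb E\langle B_{12},\Delta\mathsf T\rangle.$$

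Since $\lambda\tau^2\le\lambda_*$ and $\nu\ge1$, we can realize $v$ as a function of $\mathcal G$ and independent noise, by rescaling the extra probe. We may therefore condition the matrices paired with $B$ on $\mathcal G$. Then (4.1) gives
$$|\partial_\tau\mathcal H|\le(\mathbb E|B|^2)^{1/2}\,o(\sqrt N).$$

The Fisher information of $v$ given $\mathcal D$ is at most $N+M$. It equals $2\partial_\nu\mathcal H$, and its derivative in $\nu$ is $-\mathbb E|B|^2$. Averaging over $\nu\in[1,1+\delta]$ therefore yields
$$|\mathcal H(1,1)-\mathcal H(0,1)|\le c\delta N+\delta^{-1/2}o(N).$$
Let $N\to\infty$ and then $\delta\to0$. ∎

## 5. Proof of Theorem 1

Let $P$ be regular and $L=L_P$. For $0\le n\le N$, $\theta\in[0,1]$ and $\mathbf s=(s_i)_{i>n}\in[0,s_*]^{N-n}$, consider the following instance of the model of §4.

- The signal-to-noise ratio of $Y$ is $\lambda+\theta$, and $\lambda_*=\lambda+1$.
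- Rows $i\le n$ have prior $P$ and $t_i=t+\theta$.
- Rows $i>n$ have prior $G$ and $t_i=t+\theta+s_i$.

Call its information $\mathcal I_n(\theta,\mathbf s)$, and put
$$\Phi_n(\theta)=\min_{\mathbf s}\Big\{\mathcal I_n(\theta,\mathbf s)+M\sum_{i>n}L(s_i)\Big\}.$$
The functions $N^{-2}\Phi_n$ are concave, uniformly bounded and uniformly Lipschitz. Also $|\Phi_n-\Phi_{n-1}|\le cN$.

### The endpoints

Clearly $\Phi_N(0)=NM\,F_N^P(\lambda,t)+o(N^2)$.

By (2.1), for $i\ne j$,
$$\partial_{s_i}\partial_{s_j}\mathcal I_0=-\tfrac12\mathbb E|\operatorname{Cov}(X_i,X_j\mid\text{data})|^2\le0.$$
So the function minimized in $\Phi_0$ is submodular, and the coordinatewise maximum of two minimizers is again a minimizer. The function is also symmetric in the $s_i$. Taking the maximum over all permutations of one minimizer produces a constant minimizer. Hence
$$\Phi_0(0)=NM\min_{0\le s\le s_*}\{g_N(\lambda,t+s)+L(s)\}+o(N^2).$$

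It now suffices to prove
$$\max_n\int_0^1|\Phi_n-\Phi_{n-1}|\,d\theta=o(N).\tag{5.1}$$
Indeed, summing over $n$ and using the Lipschitz bound then gives $\Phi_N(0)-\Phi_0(0)=o(N^2)$.

### One replacement

Let $n=n(N)$ attain the maximum in (5.1). Pass to a subsequence along which $N^{-2}\Phi_n\to\Phi$. By dominated convergence, it suffices to show that $\Phi_n(\theta)-\Phi_{n-1}(\theta)=o(N)$ at each $\theta\in(0,1)$ where $\Phi$ is differentiable. Fix such a $\theta$.

Let $\mathbf s=(s_i)_{i>n}$ be either a minimizer for $\Phi_n(\theta)$, or the restriction of a minimizer for $\Phi_{n-1}(\theta)$. We claim that in both cases
$$\mathcal I_n(\theta,\mathbf s)=\min_{0\le s\le s_*}\{\mathcal I_{n-1}(\theta,(s,\mathbf s))+ML(s)\}+o(N).\tag{5.2}$$
The first case gives $\Phi_n\ge\Phi_{n-1}-o(N)$, and the second gives the reverse inequality.

All the models in (5.2) share the same $X'$, $\mathcal D$ and $J$. By Proposition 9, (5.2) is exactly the conclusion of Theorem 6 for the matrix $J+t+\theta$. By (2.1),
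$$|I_\pi(Q)-I_\pi(Q')|\le\tfrac12\sqrt M\,|Q-Q'|.$$
So it is enough to find, for each $\delta>0$, a matrix $\hat J$ satisfying the hypotheses of Theorem 6 with $\mathbb E|\hat J-J|^2\le c\delta N$ for large $N$. We may pass to further subsequences.

**Differentiability.** Along a subsequence, $N^{-2}[\mathcal I_n(\cdot,\mathbf s)+M\sum_iL(s_i)]$ converges to a concave function $\psi$. It satisfies $\psi\ge\Phi$ and $\psi(\theta)=\Phi(\theta)$. Every supergradient of $\psi$ at $\theta$ is then a supergradient of $\Phi$. Hence $\psi$ is differentiable at $\theta$.

**A Lipschitz estimator.** Let $V$ consist of $X'$ and the numbers $X_i\cdot X_j/\sqrt N$, for $i<j$ both different from $n$. Let $\mathcal D^0$ be $\mathcal D$ without the auxiliary observations. Then $\mathcal D^0=Q^{1/2}V+Z$, where $Q$ is diagonal and $\theta\preceq Q\preceq c$. Varying $\theta$ adds a scalar to $Q$.

Both $I(X';\mathcal D)$ and $I(X';\mathcal D^0)$ equal $\mathcal I_n+o(N^2)$. By (C) and (2.1), the two corresponding mean-square errors for $V$ differ by $o(N^2)$. That is,
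$$\mathbb E\big|\mathbb E[V\mid\mathcal D]-\mathbb E[V\mid\mathcal D^0]\big|^2=o(N^2).$$
Differentiability of $\psi$ also gives, for the channel $\mathcal D^0$,
$$\lim_{h\downarrow0}\limsup_NN^{-2}\operatorname{tr}[E(Q-h)-E(Q)]=0.$$
Lemma 8 now provides a $c_\delta$-Lipschitz map $w$ with $\mathbb E|w(\mathcal D^0)-\mathbb E[V\mid\mathcal D]|^2\le\delta N^2$. It is equivariant under permutations of the columns of $X'$.

**Truncation.** Let $\Pi$ be the Euclidean projection onto the operator-norm ball of a large fixed radius $R$. In the quadratic coordinates of $\mathcal D^0$, replace $\mathsf X$ by $\Pi(\mathsf X)$. This changes nothing outside an event of exponentially small probability. It makes $\mathcal D^0$ a $c$-Lipschitz function of the standard Gaussian vector $\omega$ that generates the signal and the noise.

From $w/\sqrt N$, read off estimates $\hat m$ of $m$ and $\hat S$ of $S$, setting $\hat S_{ii}=M/N$. The diagonal of $\mathsf X\mathsf X^\top$ has total variance $O(1)$, so
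$$\mathbb E|\hat m-m|^2+\mathbb E|\hat S-S|^2\le c\delta N.$$

With $\lambda'=\lambda+\theta$, and $(\cdot)_+$ the positive part of a symmetric matrix, define
$$\Gamma(a,B)=\lambda'\,\Pi(a)^\top\Big(1+\lambda'\big(B-\Pi(a)\Pi(a)^\top\big)_+\Big)^{-1}\Pi(a),\qquad\hat J=\Gamma(\hat m,\hat S).$$
The map $\Gamma$ is $c$-Lipschitz, and $0\preceq\Gamma\preceq\lambda'R^2$. We have $J=\Gamma(m,S)$ when $\|m\|\le R$, an event whose probability tends to one. Hence $\mathbb E|\hat J-J|^2\le c\delta N$.

The law of $\hat J$ is invariant under permutations. Finally, $\hat J$ is a $c_\delta N^{-1/2}$-Lipschitz function of $\omega$, so the Gaussian Poincaré inequality gives the remaining hypothesis of Theorem 6. This proves (5.2), and with it Theorem 1. ∎

## 6. Proof of Theorem 2

For a pair $(m,S)$, write $\Sigma=S-mm^\top$ and
$$\mathcal M=\begin{pmatrix}\lambda S&\sqrt{\lambda s}\,m\\\sqrt{\lambda s}\,m^\top&s\end{pmatrix},\quad F=\Big(1+\lambda S-\frac{\lambda s}{1+s}mm^\top\Big)^{-1},\quad A=1+s-\sqrt\lambda(\mathsf y-\sqrt\lambda S).$$

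**Step 1: the convex problem.** By Schur complements, the two log-determinant terms of $\mathcal T$ add up to $\operatorname{tr}f(\mathcal M)$ plus a constant, where $f(x)=\log(1+x)-\alpha\log x$. For $\alpha\ge1$ we have $f''>0$, so $\mathcal T$ is strictly convex. It tends to $+\infty$ at the boundary of its domain and at infinity. It therefore has a unique minimizer.

Its gradient is
$$\nabla_S\mathcal T=A+\lambda F-\alpha\Sigma^{-1},\qquad\tfrac12\nabla_m\mathcal T=\Big(\alpha\Sigma^{-1}-\frac{\lambda s}{1+s}F\Big)m-\sqrt s\,\mathsf h.$$
The critical point equations are equivalent to
$$Am+\frac\lambda{1+s}Fm=\sqrt s\,\mathsf h,\qquad AS+1-F=\alpha+\sqrt s\,\mathsf hm^\top.\tag{6.1}$$
Indeed, subtracting the first equation times $m^\top$ from the second gives $(A+\lambda F)\Sigma=\alpha$.

With probability tending to one, $\|\mathsf y\|$ and $\|\mathsf h\|$ are bounded. Since $\|m\|^2\le\|S\|$ and $\|F\|\le1$, the second equation in (6.1) then bounds $\|S_*\|$. It follows that $\|\Sigma_*^{-1}\|$ is bounded too. So the spectrum of $\mathcal M_*$ lies in a fixed compact subinterval of $(0,\infty)$.

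Extend $f$ from a larger compact subinterval to $\mathbb R$, keeping $f''$ between two positive constants. The resulting function $\tilde{\mathcal T}$ has the same minimizer. It is strongly convex and has a Lipschitz gradient, with dimension-free constants. Gradient descent from $0$ therefore converges at a dimension-free geometric rate.

Each iterate can be approximated in operator norm by noncommutative polynomials in $\mathsf y,\mathsf h,\mathsf h^\top$. Normalized traces of such polynomials converge in probability, by asymptotic freeness of Gaussian matrices. Hence $|m_*|^2/M$ converges in probability to a constant $q(\lambda,s)$. All of this is locally uniform in $\lambda,s>0$, so $q$ is continuous.

**Step 2: the posterior means nearly solve (6.1).** Pass to a subsequence along which $g_N\to g$. Apply (C) in the direction $(1,1)$. For almost every $(\lambda,s)$, the function $g$ is differentiable, and there are parameters $(\lambda_N,s_N)\to(\lambda,s)$ at which
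$$\mathbb E|\operatorname{Cov}((Z,W)\mid Y,H)|^2=O(N^2).\tag{6.2}$$
We work at these parameters and drop their subscript.

Write $\langle\cdot\rangle$ for the posterior mean, and a tilde for posterior centering. Put $\mathsf X=X/\sqrt N$, $m=\langle\mathsf X\rangle$ and $S=\langle\mathsf X\mathsf X^\top\rangle$. Let $\mathsf z=Z/\sqrt N$, viewed as a symmetric matrix with zero diagonal, and let $\mathsf w=W/\sqrt N$. Then $\mathsf z\approx\mathsf y-\sqrt\lambda\,\mathsf X\mathsf X^\top$. Define
$$\zeta=\begin{pmatrix}\mathsf z\\\mathsf w^\top\end{pmatrix},\qquad\mathbf F=1-\langle\tilde\zeta\tilde\zeta^\top\rangle.$$

The gradient in $X$ of the negative log-posterior is $\sqrt N\,\mathsf R$, where $\mathsf R=(1+s-\sqrt\lambda\,\mathsf z)\mathsf X-\sqrt s\,\mathsf h$. Integration by parts gives $\langle\mathsf R\rangle=0$ and $\langle\mathsf R\mathsf X^\top\rangle=M/N$. Expanding these identities,
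$$Am-\sqrt{\lambda/s}\;\mathbf F_{12}\approx\sqrt s\,\mathsf h,\qquad AS+1-\mathbf F_{11}\approx\alpha+\sqrt s\,\mathsf hm^\top.\tag{6.3}$$

The first block row of $(1+\mathcal M)^{-1}$ is $\big(F,-\frac{\sqrt{\lambda s}}{1+s}Fm\big)$. Let $B$ be the matrix $\mathbf F(1+\mathcal M)-1$ with its last $M$ rows set to zero. If $B\approx0$, then (6.3) shows that (6.1) holds up to $\approx$. We now prove that $B\approx0$.

Let $\mathcal D_j$ be the data not involving row $j$. Removing a row changes the information by $O(N)$. As in §5, (C) shows that $m$ and $S$ change only up to $\approx$. By (6.3), $B$ is $\approx$ a polynomial in $\mathsf y,\mathsf h,m,S$ and their transposes. So $B\approx B_j$ for a tame $\mathcal D_j$-measurable matrix $B_j$ whose row and column $j$ vanish. By symmetry this holds uniformly in $j$.

Let $v$ be the vector of observations involving row $j$, indexed by $\{1,\dots,N+M\}\setminus\{j\}$. Given $\mathcal D_j$ and the other rows, $v$ is centered Gaussian. Its covariance is the corresponding minor of $1+\mathsf A\mathsf A^\top$, where
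$$\mathsf A=\begin{pmatrix}\sqrt\lambda\,\mathsf X\\\sqrt s\end{pmatrix},\qquad\langle\mathsf A\mathsf A^\top\rangle=\mathcal M.$$

The score $\rho=-\nabla\log p(v\mid\mathcal D_j)$ has Jacobian $1-C_j$, where $C_j$ is the posterior covariance of the noise $\sqrt N\zeta e_j$. Integrate by parts, first against $p$ and then against the Gaussian law. Outside row and column $j$ we get
$$1=\mathbb E[\rho v^\top\mid\mathcal D_j]=\mathbb E[(1-C_j)(1+\mathcal M)\mid\mathcal D_j].$$

Since $\mathbf F=N^{-1}\sum_j(1-C_j)$, it follows that
$$\mathbb E|B|^2=\frac1N\sum_j\mathbb E\operatorname{tr}\Big[(B-B_j)^\top\big((1-C_j)(1+\mathcal M)-1\big)\Big].$$
By (6.2), $N^{-1}\sum_j\mathbb E|C_j|^2=O(N)$. The Cauchy–Schwarz inequality gives $\mathbb E|B|^2=o(N)$.

**Step 3: identification.** We now have $(A+\lambda F)\Sigma\approx\alpha$, and with probability tending to one all these matrices have bounded norm. So the spectral projection $\Pi_0$ of $\Sigma$ onto a sufficiently small fixed interval $[0,c]$ has rank $o(N)$, in probability.

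At the point $(m,S+\Pi_0)$, the spectrum of $\mathcal M$ lies in a fixed compact subinterval of $(0,\infty)$, which we may include in the interval of Step 1. At that point $|\nabla\tilde{\mathcal T}|^2=o(N)$ in probability. Strong convexity gives $|m-m_*|^2=o(N)$ in probability.

Since $2\partial_sg_N=1-\mathbb E|m|^2/M$, we conclude that $2\partial_sg=1-q$ almost everywhere. By continuity, every subsequential limit is
$$g(\lambda,s)=\iota_\alpha(\lambda)+\frac12\int_0^s(1-q(\lambda,u))\,du.$$
The convergence is uniform in $s$ by (2.4). Theorem 1 completes the proof. ∎

Step 2 holds for every $\alpha>0$. The condition $\alpha\ge1$ is used only to select a solution of (6.1).

## 7. Proofs of the corollaries

Put
$$D_\lambda(s)=g_N(\lambda,s)-g_N(\lambda,0),\qquad d_N(\lambda)=\sup_{s\ge0}\{-L_P(s)-D_\lambda(s)\}\ge0.$$
Theorem 1 says that
$$F_N^P(\lambda,0)=\iota_\alpha(\lambda)-d_N(\lambda)+o(1).\tag{7.1}$$
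By (2.1), $D_\lambda(s)$ is nonincreasing in $\lambda$. So $d_N$ is nondecreasing in $\lambda$.

Revealing all the other columns lowers the error on a given column, and reduces its estimation to the rank-one problem. Integrating this inequality in $s$ and using (1.1),
$$D_\lambda(s)\ge\mathcal R^G(\lambda,s)-\mathcal R^G(\lambda,0)-o(1),$$
uniformly in $s$. By Lemma 7, $\inf_s\{\mathcal R^G(\lambda,s)+L_P(s)\}=\mathcal R^P(\lambda,0)$. Hence
$$\limsup_Nd_N(\lambda)\le\mathcal R^G(\lambda,0)-\mathcal R^P(\lambda,0).\tag{7.2}$$

### Proof of Corollary 3

Let $\lambda_c=\sup\{\lambda\ge0:d_N(\lambda)\to0\}$. Since $\mathcal R^G(\lambda,0)\le\lambda/4$, (7.2) gives $\lambda_c\ge\lambda_1(P)$. The statements on the information follow from (7.1) and monotonicity. The statement on the MMSE follows by concavity in $\lambda$. For the Rademacher prior, $F_N^P\le\log2$ while $\iota_\alpha$ is unbounded, so $\lambda_c<\infty$.

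It remains to study $\mathcal O$. Write $F(t)=F_N^P(\lambda,t)$. The quantity inside the limits defining $\mathcal O$ equals $1-2F'(t)$.

*Suppose $\lambda>\lambda_c$.* Along a subsequence, $d_N\ge2\delta>0$. Since $-L_P\le\gamma$, near-maximizers $s_N$ in the definition of $d_N$ satisfy $s_N\ge\delta$. Theorem 1 and (2.4) give
$$tF'(t)\le F(t)-F(0)\le\frac t{2(1+\delta)}+o(1).$$
Thus $\mathcal O(\lambda)\ge\delta/(1+\delta)$.

*Suppose $\lambda<\lambda'<\lambda_c$.* We need two estimates for the Gaussian model:
$$D_\lambda(s)-D_{\lambda'}(s)\ge c_1\min(s,1)^2,\qquad2D_\lambda'(s)\ge1-c_2s.\tag{7.3}$$

For the first, let $V=(X_i\cdot X_j/\sqrt N)_{i<j}$ and $U=(H_i\cdot H_j/\sqrt N)_{i<j}$. Then $\mathbb E[U\mid X,Y]=sV$. By (2.1) and the Cauchy–Schwarz inequality,
$$-2NM\,\partial_\lambda D_\lambda(s)=\mathbb E\big|\mathbb E[V\mid Y,H]-\mathbb E[V\mid Y]\big|^2\ge\frac{s^2\big(\mathbb E|V-\mathbb E[V\mid Y]|^2\big)^2}{\mathbb E|U|^2}.$$
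The right side is at least $cN^2s^2/(1+s)^2$, because $\iota_\alpha'>0$. Integrate over $[\lambda,\lambda']$.

For the second, write $X=X_0O$, with $X_0$ Gaussian and $O$ independent and Haar on $SO(M)$. Since $Y$ depends on $X$ only through $X_0$, we have $NM\,D_\lambda(s)\ge I(O;H\mid X_0)$. Bound relative entropy by the logarithm of the second moment of the likelihood ratio, and use concentration on $SO(M)$. This gives
$$D_\lambda(s)\ge\frac s2-\frac1{NM}\mathbb E\log\mathbb E_Oe^{s\langle X_0,X_0O\rangle}\ge\frac s2-\frac{cs^2\,\mathbb E|X_0^\top X_0|^2}{NM^2}\ge\frac s2-cs^2.$$
Concavity and $D_\lambda(s)\le s/2$ now give the second estimate in (7.3).

Since $d_N(\lambda')\to0$, we have $L_P\ge-D_{\lambda'}-o(1)$ uniformly. Theorem 1 yields
$$F(t)-F(0)\ge\inf_s\{D_\lambda(s+t)-D_{\lambda'}(s)\}-o(1).$$
For small $t$, use the first estimate in (7.3) when $s\ge\sqrt{t/c_1}$, and the second otherwise. The infimum is then at least $\frac t2(1-c\sqrt t)$. Since also $F(t)-F(0)\le t/2$,
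$$F'(t)\ge\frac{F(2t)-F(t)}t\ge\frac12-c\sqrt t-o(1).$$
So $\mathcal O(\lambda)=0$. ∎

### Proof of Corollary 4

Fix $N$ and take $t=0$. The increase in information from rank $M-1$ to rank $M$ equals the information between column $M$ and $Y$. By data processing, it is nonincreasing in $M$. Hence $F_N^P(\lambda,0)$ is nonincreasing in $M$.

For $M=o(N)$, compare with rank $1$ and with rank $\lfloor\alpha N\rfloor$. By (1.1), (7.1) and (7.2), every limit point of $F_N^P(\lambda,0)$ lies in the interval
$$\big[\mathcal R^P(\lambda,0)+\iota_\alpha(\lambda)-\mathcal R^G(\lambda,0),\ \mathcal R^P(\lambda,0)\big].$$

It remains to show that $\iota_\alpha(\lambda)\to\mathcal R^G(\lambda,0)$ as $\alpha\to0$. By a diagonal argument, this follows from the Gaussian case of the corollary. In that case, observing the diagonal of $Y$ adds $O(M)$ to the information. By (2.2), replacing $XX^\top/N$ by the projection onto its range changes the information by $O(M\sqrt{NM})=o(NM)$.

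For a uniformly random projection of rank $o(N)$, Husson and Ko [1, §8] obtain the limit $\lambda/4$ if $\lambda\le1$, and $\frac12\log\lambda+\frac1{4\lambda}$ otherwise. This equals $\mathcal R^G(\lambda,0)$. ∎

### Proof of Corollary 5

A stationary point of (1.2) satisfies
$$\varepsilon=2i_P'(r)>0,\qquad r=\frac{\lambda(1-\varepsilon)}{1+\alpha\lambda(2\varepsilon-\varepsilon^2)}.$$
Let $v$ be its value. Since $F_N^P\le\log2$, we may assume $v\le\log2$. Concavity gives $i_P(r)\ge r\varepsilon/2$, so $\lambda\varepsilon$ is bounded. Then $c\lambda\le r\le\lambda$, and hence $\varepsilon\le e^{-c\lambda}$.

Take $s=1/\varepsilon-1-r$ and $d=1/(1+s)=\varepsilon/(1-r\varepsilon)$. By Lemma 7,
$$\gamma(s)+L_P(s)=i_P(r)+\tfrac12\log(1-r\varepsilon).$$

In the Gaussian model, $X=\sqrt{1-d}\,X_0+\sqrt d\,X_1$, where $X_0=\sqrt d\,H$ and $X_1$ are independent standard Gaussian matrices. Add the diagonal to $Y$, with GOE noise; this only increases the information. Write $Y$ in the eigenbasis of $X_0X_0^\top/N$, whose eigenvalues we call $x_i$. Given $H$, the $(i,j)$ entry has variance
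$$1+\lambda d^2M/N+\lambda d(1-d)(x_i+x_j)\qquad(i<j).$$
The Gaussian maximum-entropy bound gives
$$\limsup_Ng_N(\lambda,s)\le\gamma(s)+\frac1{4\alpha}\int\log\big(1+\alpha\lambda d^2+\lambda d(1-d)x\big)\,(\pi_\alpha*\pi_\alpha)(dx),\tag{7.4}$$
where $\pi_\beta$ is the Marchenko–Pastur law with mean and variance $\beta$.

The classical convolution $\pi_\alpha*\pi_\alpha$ and the free convolution $\pi_{2\alpha}$ have the same first three moments. The fourth moment of the former is larger by $2\alpha^2$. So, as $\lambda\to\infty$, the last term of (7.4) is smaller than its analogue for $\pi_{2\alpha}$ by $(\alpha/8+o(1))(\lambda\varepsilon)^4$.

The Marchenko–Pastur law satisfies
$$\int\log(1+ax)\,\pi_\beta(dx)=\min_{e>0}\{\log(1+\beta ae)+\beta(e-1-\log e)\},$$
as one checks by differentiating in $a$. Apply this with $\beta=2\alpha$, $a=\lambda d(1-d)/(1+\alpha\lambda d^2)$ and the test value $e=1-r\varepsilon$. Theorem 1 gives
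$$\limsup_NF_N^P(\lambda,0)\le i_P(r)-\frac{r\varepsilon}2+\frac1{4\alpha}\log\Big(1+\alpha\lambda\big(2\varepsilon-\varepsilon^2+(d-\varepsilon)^2\big)\Big)-\Big(\frac\alpha8+o(1)\Big)(\lambda\varepsilon)^4.$$
Since $\lambda(d-\varepsilon)^2=O(\lambda^3\varepsilon^4)$, the right side equals $v-(\alpha/8+o(1))(\lambda\varepsilon)^4$. This is less than $v$ for large $\lambda$. ∎
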